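\documentclass[10pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tq}{\tilde q}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{teor}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Determination of a typical periodic potential from the spectrum of the Schr\"odinger operator on a flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\T=\R^n/L$ be a flat torus of dimension $n\ge2$. Consider the eigenvalue problem
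\[
\big((-\ii\nabla+\theta)^2+q(x)\big)u=\lambda u\quad\mbox{on }\T,
\]
where $q$ is a real potential and $\theta\in\R^n$. We prove that the eigenvalues determine a typical $q$, among all bounded real potentials, up to the transformations $q(x)\mapsto q(\pm x+x_0)$. This holds almost surely for a family of Gaussian random potentials, and also on a dense $G_\delta$ subset of $C^\infty(\T)$. For almost every lattice $L$, the single spectrum at $\theta=0$ is enough.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a lattice in $\R^n$ and let $\T=\R^n/L$. We study the inverse problem of finding a real potential $q$ on $\T$ from the eigenvalues of the operators \eqref{Operator} below. The question is whether two potentials with the same eigenvalues must differ only by a translation and a reflection.

In physical terms, $q$ is the potential of a crystal and the eigenvalues are its energy bands. Roughly speaking, the gaps between the bands reveal the moduli of the Fourier coefficients of $q$. The difficulty is to recover their phases.

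We first fix the notation. Let $\Gamma=\{\beta\in\R^n:\beta\cdot d\in2\pi\Z\mbox{ for all }d\in L\}$ and write
\[
q(x)=\sum_{\beta\in\Gamma}q_\beta e^{\ii\beta\cdot x},\qquad q_{-\beta}=\overline{q_\beta}.
\]
For $q\in L^\infty(\T;\R)$ and $\theta\in\R^n$, the operator
\begin{equation}\label{Operator}
H_q(\theta)=(-\ii\nabla+\theta)^2+q
\end{equation}
on $L^2(\T)$ has eigenvalues $\lambda_1(q,\theta)\le\lambda_2(q,\theta)\le\cdots$, repeated according to multiplicity. The sequence at $\theta=0$ is the \emph{periodic spectrum}. The family of all these sequences is the \emph{Floquet spectrum}. Both are constant on the class
\begin{equation}\label{Orbit}
[q]=\{q(\pm\,\cdot+x_0):x_0\in\R^n\},
\end{equation}
see Section \ref{SecInvariance}. When only the periodic spectrum is given, we impose the usual condition
\begin{equation}\label{Lattice}
d,d'\in L,\quad |d|=|d'|\quad\Longrightarrow\quad d'=\pm d.
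\end{equation}
It holds outside a countable union of hypersurfaces in the space of lattices. There are then two questions.
\begin{enumerate}
\item Does the Floquet spectrum of a typical potential $q$ determine $[q]$?
\item Under \eqref{Lattice}, does the periodic spectrum alone determine it?
\end{enumerate}

For $n=1$ both answers are negative. McKean and Trubowitz \cite{MT} showed that the isospectral set of a smooth potential is a torus, in general of infinite dimension. In higher dimensions the subject begins with Eskin, Ralston and Trubowitz \cite{ERT1,ERT2}. They proved that the Floquet spectrum determines the spectra of the one-dimensional averages of $q$. They also proved that, for analytic potentials and under \eqref{Lattice}, the periodic spectrum determines the Floquet spectrum. Gordon and Kappeler \cite{GK} studied separable potentials, which inherit the one-dimensional non-uniqueness. See \cite{Ku} for a survey.

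Rigidity has been obtained for special families. For $n=2$, a $C^\infty$-dense family of potentials whose isospectral sets are finite modulo translations was constructed in \cite{ERT2}. Waters \cite{Wa} extended this work with a further dense class of analytic potentials. For $n=3$, Veliev \cite{Ve} reconstructed from the Floquet spectrum the members of a dense class of trigonometric polynomials, with uniqueness inside that class. To our knowledge, both questions have remained open in every dimension $n\ge2$, whether ``typical'' is understood in the sense of measure or of category. The situation is different on negatively curved surfaces with simple length spectrum, where Guillemin and Kazhdan \cite{GuK} proved uniqueness. There the closed geodesics are isolated, and the spectrum gives the X-ray transform of $q$. On a torus it gives only averages over families of parallel geodesics.

In this paper we answer both questions affirmatively, in both senses and for all $n\ge2$. Our first step resembles the scheme used by Montalto \cite{Mo}, after Stefanov and Uhlmann \cite{SU}, for the hyperbolic Dirichlet-to-Neumann map. In that scheme the phase of a highly oscillating solution singles out a geodesic. The successive terms of its amplitude give integral transforms of the coefficients, and these are separated by varying the direction. The spectral invariants that we obtain are, in substance, those of \cite{ERT1,ERT2,Ve}. The new step is their inversion. We use rare clusters of high-frequency Fourier coefficients of $q$ itself as probes of its low-frequency coefficients.

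\subsection*{Main result}
\addcontentsline{toc}{subsection}{Main result}

\begin{defi}\label{DefIso}
Two potentials $q,\tq\in L^\infty(\T;\R)$ are \emph{isospectral} if they have the same Floquet spectrum, or if $L$ satisfies \eqref{Lattice} and they have the same periodic spectrum. We call $q$ \emph{rigid} if every $\tq\in L^\infty(\T;\R)$ isospectral to $q$ belongs to $[q]$.
\end{defi}

Choose $\Gamma_+\subset\Gamma$ containing exactly one of $\pm\beta$ for each $\beta\ne0$. Let $\xi_0$ be a standard real Gaussian variable and let $\xi_\beta$, $\beta\in\Gamma_+$, be standard complex Gaussian variables, all independent. Put $\xi_{-\beta}=\overline{\xi_\beta}$ and
\begin{equation}\label{Random}
q(x)=\xi_0+\sum_{\beta\in\Gamma\setminus0}|\beta|^{-s}\xi_\beta e^{\ii\beta\cdot x}.
\end{equation}
Apart from its mean, this is the Gaussian field with covariance $(-\Delta)^{-s}$.

\begin{teor}\label{Main}
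Let $n\ge2$, let $L$ be any lattice in $\R^n$, and let $s\ge8n+17$. Then the potential \eqref{Random} is almost surely rigid. That is, with probability one, every $\tq\in L^\infty(\T;\R)$ isospectral to $q$ has the form
\[
\tq(x)=q(x+x_0)\qquad\mbox{or}\qquad\tq(x)=q(-x+x_0).
\]
\end{teor}

\begin{remark}
The exceptional null set does not depend on $\tq$, and $\tq$ need not be typical or close to $q$. Some exceptional set is necessary. A potential $v(\beta\cdot x)$ of one variable has all the isospectral deformations of \cite{MT}. We have not tried to optimize the bound on $s$.
\end{remark}

The proof has three steps. First, a geometrical optics expansion of the trace shows that $q$ and $\tq$ have nearly the same Fourier moduli at high primitive frequencies. It also shows that they share one cubic expression $\tau(b)$ for each direction $b$ in each rational plane. Second, we find frequencies $b$ near which $q$ has two or three unusually large coefficients with prescribed phases. At these frequencies $\tau(b)$ is, to leading order, linear in one or two fixed coefficients of the potential. Third, we prescribe the phases so that this linear expression is as large as possible. The potential $\tq$ can match it only if it has the same Fourier moduli as $q$ and the same real parts of triple products. These data determine $[q]$.

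The same arguments give the statement for smooth potentials.

\begin{corollary}\label{Baire}
Let $n\ge2$ and let $L$ be any lattice. The rigid potentials form a dense $G_\delta$ subset of $C^\infty(\T;\R)$, and of $H^m(\T;\R)$ for every integer $m>n/2$.
\end{corollary}

\section{Preliminaries}

We begin with two facts about the direct problem. Put $\|q\|_A=\sum_\beta|q_\beta|$. This is finite when $q\in H^m$ with $m>n/2$. Let $\psi(u)=|u|(1-|u|)$ for $|u|\le1$, and note that $\psi(u-1)=\psi(u)$ for $0\le u\le1$. For $\beta_1+\dots+\beta_r=0$ and $\sigma\in[0,1]^r$, set
\begin{equation}\label{DefQ}
Q=-\sum_{i<j}\beta_i\cdot\beta_j\,\psi(\sigma_i-\sigma_j).
\end{equation}

\begin{lemma}\label{Trace}
We have $Q\ge0$. If $\|q\|_A<\infty$ and $\Real t>0$, then
\begin{equation}\label{TraceFormula}
\tr e^{-tH_q(\theta)}=\frac{|\T|}{(4\pi t)^{n/2}}\sum_{d\in L}e^{-\ii\theta\cdot d}e^{-|d|^2/4t}F_d(t),
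\end{equation}
where
\begin{equation}\label{Amplitude}
F_d(t)=\sum_{r\ge0}\frac{(-t)^r}{r!}\sum_{\beta_1+\dots+\beta_r=0}q_{\beta_1}\cdots q_{\beta_r}\int_{[0,1]^r}e^{\ii\sum_j\sigma_j\beta_j\cdot d}\,e^{-tQ}\,d\sigma
\end{equation}
and the term $r=0$ equals $1$. Moreover, $F_{-d}=F_d$.
\end{lemma}

\begin{proof}
Let $t>0$, and let $K_t$ be the heat kernel of $-\Delta+q$ on $\R^n$. The trace equals $\sum_de^{-\ii\theta\cdot d}\int_\T K_t(x+d,x)\,dx$. By the Feynman--Kac formula \cite{Si},
\[
K_t(x+d,x)=\frac{e^{-|d|^2/4t}}{(4\pi t)^{n/2}}\,\E\exp\Big(-t\int_0^1q(x+\sigma d+\sqrt{2t}\,B_\sigma)\,d\sigma\Big),
\]
where $B$ is the standard Brownian bridge in $\R^n$. Expand the exponential and insert the Fourier series of $q$. Integration in $x$ forces $\sum\beta_j=0$. Each coordinate of $B_\sigma-B_{\sigma'}$ has variance $\psi(\sigma-\sigma')$. Hence $\sum\beta_j\cdot B_{\sigma_j}$ has variance $Q$. This proves $Q\ge0$, and it proves \eqref{TraceFormula} for $t>0$. Since $|F_d(t)|\le e^{|t|\|q\|_A}$ for $\Real t\ge0$, both sides are holomorphic in $\Real t>0$. The substitution $\sigma_j\mapsto1-\sigma_j$ gives $F_{-d}=F_d$.
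\end{proof}

The second fact is a theorem of Smith \cite{Sm}. Let $V$ be a bounded real potential on a closed $n$-dimensional manifold and let $m\ge0$ be an integer. Then $V\in H^m$ if and only if
\[
t^{n/2}\tr\big(e^{-t(-\Delta+V)}-e^{t\Delta}\big)=c_1t+\dots+c_{m+1}t^{m+1}+O(t^{m+2}),\qquad 0<t\le1,
\]
for some constants $c_j$. The left side depends only on the spectrum, so we have the following.

\begin{lemma}\label{Regularity}
If $q,\tq\in L^\infty(\T;\R)$ are isospectral and $q\in H^m$, then $\tq\in H^m$.
\end{lemma}

\subsection{Rational subspaces and the X-ray transform}

A subspace $\Pi\subset\R^n$ is \emph{rational} if it is spanned by elements of $\Gamma$. In that case $\Pi^\perp$ is spanned by elements of $L$. Put
\[
q^\Pi(x)=\sum_{\beta\in\Gamma\cap\Pi}q_\beta e^{\ii\beta\cdot x}.
\]
For $d\in L\setminus0$, the function $q^{d^\perp}(x)=\int_0^1q(x+\sigma d)\,d\sigma$ is the X-ray transform of $q$ over the closed geodesics in direction $d$.

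An element of $\Gamma\setminus0$ is \emph{primitive} if it does not belong to $k\Gamma$ for any integer $k\ge2$. Every $\beta\in\Gamma\setminus0$ is uniquely of the form $g(\beta)\delta$, with $g(\beta)$ a positive integer and $\delta$ primitive. If $\Pi$ is a rational plane, we fix a basis of $\Lambda=\Gamma\cap\Pi$. We write $[x,y]$ for the determinant of $x,y\in\Pi$ in this basis. It is an integer when $x,y\in\Lambda$.

\subsection{Invariance of the spectrum}\label{SecInvariance}

Translation by $x_0$ is a unitary equivalence between $H_q(\theta)$ and $H_{q(\cdot+x_0)}(\theta)$. The antiunitary map $u(x)\mapsto\overline{u(-x)}$ intertwines $H_q(\theta)$ and $H_{q(-\cdot)}(\theta)$. Hence all members of \eqref{Orbit} are isospectral. On Fourier coefficients, these transformations multiply $q_\beta$ by a character of $\Gamma$ and replace $q_\beta$ by $\overline{q_\beta}$, respectively. Adding the same constant to $q$ and $\tq$ preserves isospectrality.

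\subsection{A multilinear estimate}

For $r\ge2$ and any integer $l\ge0$,
\begin{equation}\label{Multilinear}
\sum_{\beta_1+\dots+\beta_r=0}|q_{\beta_1}\cdots q_{\beta_r}|\sup_\sigma Q^l\le C_{r,l}\,\|q\|_A^{r-2}\sum_\beta|\beta|^{2l}|q_\beta|^2 .
\end{equation}
Indeed, the $\beta_j$ add up to zero, so the two longest among them have comparable length. Therefore $Q^l\le C\sum_{i\ne j}|\beta_i|^l|\beta_j|^l$. For each pair $i\ne j$, fix the other $r-2$ frequencies and apply the Cauchy--Schwarz inequality.

\section{Determination along rational directions}

Throughout this section, $m>n/2$ is an integer, $q\in H^m(\T;\R)$, and $\tq$ is isospectral to $q$. Thus $m\ge2$, and $\tq\in H^m$ by Lemma \ref{Regularity}.

\subsection*{Geometrical optics expansion of the trace}
\addcontentsline{toc}{subsection}{Geometrical optics expansion of the trace}

Take $1/t=1+\ii\lambda$ with $\lambda\gg1$. Then \eqref{TraceFormula} is a sum of highly oscillating terms, one for each family of closed geodesics, with phase $-\lambda|d|^2/4$ and amplitude $F_d$. This use of complex time is due to Colin de Verdi\`ere \cite{CdV}. For $j\le m+2$, define
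\begin{equation}\label{Coefficients}
a_j(d;q)=\sum_{r=0}^j\frac{(-1)^j}{r!\,(j-r)!}\sum_{\beta_1+\dots+\beta_r=0}q_{\beta_1}\cdots q_{\beta_r}\int_{[0,1]^r}e^{\ii\sum_i\sigma_i\beta_i\cdot d}\,Q^{j-r}\,d\sigma ,
\end{equation}
where $Q=0$ for $r\le1$ and $0^0=1$. By \eqref{Multilinear}, these sums converge absolutely and are bounded uniformly in $d$. They are the averages of the usual transport amplitudes along the segments from $x$ to $x+d$. For example, $a_1=-q_0$, and $2a_2(d;q)$ is the mean square of the X-ray transform $q^{d^\perp}$.

For $\Real z\ge0$, the Taylor polynomial of degree $l$ of $e^{-z}$ has error at most $2|z|^l\min(1,|z|)$. Apply this in \eqref{Amplitude}, with $z=tQ$ and $l=m+2-r$, for $2\le r\le m+2$. The terms with larger $r$ add up to $O(|t|^{m+3})$. By \eqref{Multilinear} and dominated convergence,
\begin{equation}\label{Expansion}
F_d(t)=\sum_{j=0}^{m+2}a_j(d;q)t^j+o(|t|^{m+2})\qquad\mbox{as }t\to0,\ \Real t>0,
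\end{equation}
uniformly in $d$.

\begin{prop}\label{Invariants}
For all $j\le m+2$, all $d\in L$ and all rational subspaces $\Pi$,
\[
a_j(d;q^\Pi)=a_j(d;\tq^{\,\Pi}).
\]
\end{prop}

\begin{proof}
First let $\Pi=\R^n$. If the Floquet spectra agree, take Fourier coefficients in $\theta$ in \eqref{TraceFormula}. This gives $F_d=\tilde F_d$, and the claim follows from \eqref{Expansion}.

Suppose instead that \eqref{Lattice} holds and the periodic spectra agree. Assume the claim for all indices less than $j$. Subtract the formulas \eqref{TraceFormula} for $q$ and $\tq$ at $\theta=0$ and $1/t=1+\ii\lambda$. By \eqref{Expansion},
\[
\sum_{d\in L}e^{-|d|^2/4}e^{-\ii\lambda|d|^2/4}\big(a_j(d;q)-a_j(d;\tq)\big)\longrightarrow0\qquad\mbox{as }\lambda\to\infty.
\]
The series converges absolutely. Multiply it by $e^{\ii\lambda|d_0|^2/4}$, average over $0\le\lambda\le N$, and let $N\to\infty$. By \eqref{Lattice}, only $d=\pm d_0$ survive. Since $a_j$ is even in $d$, we get $a_j(d_0;q)=a_j(d_0;\tq)$.

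Now we vary the direction. Let $e\in L\setminus0$. Replace $d$ by $d+Ne$ in \eqref{Coefficients} and let the integer $N$ tend to infinity. If all the $\beta_i$ are orthogonal to $e$, the integral does not change. Otherwise it tends to zero by the Riemann--Lebesgue lemma. By dominated convergence,
\[
a_j(d+Ne;q)\longrightarrow a_j(d;q^{e^\perp}).
\]
So the equality passes from $q,\tq$ to $q^{e^\perp},\tq^{\,e^\perp}$. Repeat this with elements of $L$ that span $\Pi^\perp$.
\end{proof}

In particular $q_0=\tq_0$. We subtract this constant, and assume from now on that both potentials have mean zero.

\subsection*{Comparison along lines and planes}
\addcontentsline{toc}{subsection}{Comparison along lines and planes}

For primitive $\delta$, define $E_\delta\ge0$ by
\[
E_\delta^2=|\delta|^{-2}|q_\delta|^2+\sum_{k\ge2}k^{2m}|q_{k\delta}|^2 .
\]
For a rational plane $\Pi$ and a primitive $b\in\Lambda=\Gamma\cap\Pi$, define
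\begin{equation}\label{Tau}
\tau(b;q)=2\Real\sum_{k\ge1}\overline{q_{kb}}\sum_{\substack{c\in\Lambda\\ [c,b]\ne0}}\frac{c\cdot(kb-c)}{[c,b]^2}\,q_c\,q_{kb-c}.
\end{equation}
The next theorem contains all that the proof of Theorem \ref{Main} uses about the spectrum.

\begin{teor}\label{Directional}
There is a constant $C$, depending only on $L$, $m$ and an upper bound for $\|q\|_{H^m}$, such that
\begin{description}
\item{(i)} $\|\tq\|_{L^2}=\|q\|_{L^2}$ and $\|\tq\|_{H^m}\le C$;
\item{(ii)} $\big||\tq_\delta|-|q_\delta|\big|\le CE_\delta$ and $|\tq_{k\delta}|\le Ck^{-m}E_\delta$, for all primitive $\delta$ and all $k\ge2$;
\item{(iii)} $\tau(b;\tq)=\tau(b;q)$, for every rational plane $\Pi$ and every primitive $b\in\Gamma\cap\Pi$.
\end{description}
\end{teor}

\begin{proof}
Fix a primitive $\delta$. Put $N_l=\sum_{k\ne0}|k\delta|^{2l}|q_{k\delta}|^2$, and define $\tilde N_l$ in the same way from $\tq$. Since $\Gamma$ is discrete, $N_j\le CN_l$ for $j\le l$, and $\|q^{\R\delta}\|_A\le CN_1^{1/2}$.

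Apply Proposition \ref{Invariants} with $\Pi=\R\delta$, $d=0$ and $j=l+2$, where $0\le l\le m$. In \eqref{Coefficients} the terms $r\le1$ vanish. The term $r=2$ equals
\[
\frac{(-1)^l}{2\,l!}\,N_l\int_0^1\psi(u)^l\,du .
\]
For $r\ge3$, the $r$-th term is bounded by $C\|q^{\R\delta}\|_A^{r-2}N_{l+2-r}$, by \eqref{Multilinear}. The cases $l=0$ and $l=1$ give
\[
\tilde N_0=N_0,\qquad|\tilde N_1-N_1|\le C\big(N_1^{1/2}+\tilde N_1^{1/2}\big)N_0 .
\]
Hence $\tilde N_1\le C$, and the $A$-norms of $q^{\R\delta}$ and $\tq^{\,\R\delta}$ are bounded by $C$. It follows that $|\tilde N_l-N_l|\le C(N_{l-1}+\tilde N_{l-1})$ for $1\le l\le m$. By induction,
\begin{equation}\label{LineNorms}
\tilde N_l\le CN_l,\qquad|\tilde N_l-N_l|\le CN_{l-1},\qquad1\le l\le m.
\end{equation}
Summing over all rational lines gives (i).

Next, divide the second inequality in \eqref{LineNorms}, with $l=m$, by $|\delta|^{2m}$, and subtract the identity $\tilde N_0=N_0$. The terms $k=\pm1$ cancel, and we obtain
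\[
\sum_{k\ge2}(k^{2m}-1)|\tq_{k\delta}|^2\le\sum_{k\ge2}(k^{2m}-1)|q_{k\delta}|^2+C|\delta|^{-2m}N_{m-1}\le CE_\delta^2 .
\]
This gives the bound on $\tq_{k\delta}$. Using $\tilde N_0=N_0$ once more, we get $\big||\tq_\delta|^2-|q_\delta|^2\big|\le CE_\delta^2$. Since $|x-y|^2\le|x^2-y^2|$ for $x,y\ge0$, this proves (ii).

For (iii), choose $d\in L$ orthogonal to $b$ but not to $\Pi$. Then $c\cdot d=\kappa[c,b]$ for all $c\in\Pi$, with a constant $\kappa\ne0$. We compute $a_4(Nd;q^\Pi)$ for integers $N\ge1$. For $y\in2\pi\Z\setminus0$,
\[
\int_0^1\psi(u)e^{\ii yu}\,du=-\frac2{y^2},\qquad\int_0^1\psi(u)^2e^{\ii yu}\,du=-\frac{24}{y^4}.
\]
The term $r=4$ of \eqref{Coefficients} does not depend on $N$. The term $r=2$ is a constant plus a multiple of $N^{-4}$.

In the term $r=3$, symmetry allows us to replace $Q$ by $-3\beta_1\cdot\beta_2\,\psi(\sigma_1-\sigma_2)$. Integration in $\sigma_3$ then forces $\beta_3\cdot d=0$, that is, $\beta_3\in\Z b$. The triples with $\beta_1\cdot d=0$ contribute a constant. The other triples contribute
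\[
\frac1{N^2}\sum_{\substack{\beta_1+\beta_2+\beta_3=0\\ \beta_3\in\Z b,\ \beta_1\in\Lambda\setminus\Z b}}\frac{\beta_1\cdot\beta_2}{(\beta_1\cdot d)^2}\,q_{\beta_1}q_{\beta_2}q_{\beta_3}=\frac{\tau(b;q)}{\kappa^2N^2}.
\]
Thus $a_4(Nd;q^\Pi)$ is a polynomial in $N^{-2}$ whose linear coefficient is $\kappa^{-2}\tau(b;q)$. By Proposition \ref{Invariants}, this polynomial is the same for $\tq$.
\end{proof}

\section{Determination of the potential}

Now let $q$ be the random potential \eqref{Random}, with its mean subtracted. Let $m$ be the largest integer less than $s-n/2$, and put
\[
\alpha=s-m,\qquad\gamma=\frac1{4\alpha}.
\]
Since $n\ge2$ and $s\ge8n+17$,
\begin{equation}\label{Exponents}
1<\alpha\le\frac n2+1,\qquad m>14\alpha+1 .
\end{equation}
Almost surely, $q\in H^m$ and $\sup_{\beta\ne0}|\xi_\beta|/|\beta|<\infty$. For primitive $\delta$, set
\[
Y_\delta=\Big(\sum_{k\ge2}k^{-2\alpha}|\xi_{k\delta}|^2\Big)^{1/2}.
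\]
Then $\E Y_\delta\le C$ uniformly in $\delta$. Almost surely,
\begin{equation}\label{Envelope}
E_\delta\le C|\delta|^{-s}(1+Y_\delta)\qquad\mbox{for all primitive }\delta,
\end{equation}
where the constant depends on the sample.

\subsection*{High-frequency coefficients as probes}
\addcontentsline{toc}{subsection}{High-frequency coefficients as probes}

Fix a rational plane $\Pi$ and a set $P\subset\Lambda=\Gamma\cap\Pi$ with two or three elements. Choose a unit vector $\omega\in\Pi$ that is neither parallel nor orthogonal to any difference $p-p'$ of distinct elements of $P$. Let $D\subset\Pi$ be a closed disc centered at $\omega$, of radius at most $1/4$, all of whose points have the same property.

We need frequencies $b$ for which neither the small denominators in \eqref{Tau} nor the non-primitive vectors $kb-c$ cause a loss. For $R>0$, $k\ge1$ and $b',c\in\Lambda$, put
\[
h_R(b',k,c)=(k|c|)^{1-m}\,\frac{R^2}{[c,b']^2}\,g(kb'-c)^\alpha\qquad\mbox{if }[c,b']\ne0,
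\]
and $h_R(b',k,c)=0$ otherwise. The following lemma is proved at the end of this subsection.

\begin{lemma}\label{Arithmetic}
There is a constant $C$ with the following property. For every sufficiently large $R$, there is $b\in\Lambda\cap RD$ such that $b+p$ is primitive for all $p\in P$, and
\[
\sum_{p\in P}\sum_{k\ge1}\sum_{c\in\Lambda}h_R(b+p,k,c)^\gamma\le C.
\]
\end{lemma}

\begin{prop}\label{Probe}
Almost surely, the following holds for every $\tq$ isospectral to $q$ and every family $(z_p)_{p\in P}$ of complex numbers of modulus one. There are complex numbers $\zeta_p$ of modulus one, and nonzero real numbers $W_{pp'}$ with the sign of $(p-p')\cdot\omega$, such that
\begin{equation}\label{ProbeIdentity}
\sum_{p'\in P\setminus\{p\}}W_{pp'}\Real\Big(\overline{\zeta_p}\,\tq_{p-p'}\,\zeta_{p'}-\overline{z_p}\,q_{p-p'}\,z_{p'}\Big)=0\qquad\mbox{for every }p\in P .
\end{equation}
\end{prop}

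\begin{proof}
\textit{Choice of the frequencies.} Take $R_1$ large and $R_{\nu+1}=R_\nu^3$. Let $b_\nu$ be given by Lemma \ref{Arithmetic} with $R=R_\nu$. This sequence is deterministic. The vectors $\pm(b_\nu+p)$ are primitive and pairwise distinct, and $R_\nu/2\le|b_\nu+p|\le2R_\nu$. Let $S$ be the set of all these vectors, and let $\mathcal F$ be the $\sigma$-algebra generated by the $\xi_\beta$ with $\beta\notin S$.

For $\beta=g(\beta)\delta\in\Lambda\setminus0$, put
\[
X_\beta=\begin{cases}1+Y_\delta+|\xi_\delta|,&\delta\notin S,\\ 1+Y_\delta,&\delta\in S.\end{cases}
\]
These variables are $\mathcal F$-measurable, because $S$ consists of primitive vectors. Their expectations are uniformly bounded. Define
\[
Z_\nu=\sum_{p\in P}X_{b_\nu+p}+\sum_{p\in P}\sum_{k\ge1}\sum_{\substack{c\in\Lambda\\ [c,b_\nu+p]\ne0}}h_{R_\nu}(b_\nu+p,k,c)\,X_{k(b_\nu+p)-c}.
\]
Since $x\mapsto x^\gamma$ is subadditive, Lemma \ref{Arithmetic} gives $\E Z_\nu^\gamma\le C$. By Fatou's lemma, $K=1+\liminf Z_\nu$ is almost surely finite. The set $I=\{\nu:Z_\nu\le K\}$ is then infinite, and it is $\mathcal F$-measurable.

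The random vectors $(\xi_{b_\nu+p})_{p\in P}\in\C^P$ are independent and identically distributed. They have full support and are independent of $\mathcal F$. Condition on $\mathcal F$ and apply the second Borel--Cantelli lemma to a countable basis of open sets. We find that, almost surely,
\begin{equation}\label{Recurrence}
\mbox{every point of }\C^P\mbox{ is a subsequential limit of }(\xi_{b_\nu+p})_{p\in P},\ \nu\in I.
\end{equation}
Fix a sample with $q\in H^m$ for which \eqref{Envelope} and \eqref{Recurrence} hold. The rest of the proof is deterministic.

\medskip\noindent
\textit{The leading part of $\tau$.} Let $\tq$ and $(z_p)$ be given, and let $f$ denote either $q$ or $\tq$. By Theorem \ref{Directional}(i), (ii) and \eqref{Envelope},
\begin{align}
|f_\beta|&\le C|\beta|^{-m},&&\beta\in\Lambda\setminus0,\label{Crude}\\
|f_\beta|&\le C|\beta|^{-s}g(\beta)^\alpha X_\beta,&&\beta\in\Lambda\setminus(S\cup\{0\}),\label{OffS}\\
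\big||f_\beta|-|q_\beta|\big|&\le C|\beta|^{-s}X_\beta,&&\beta\in S.\label{OnS}
\end{align}
Fix $A\ge1$. By \eqref{Recurrence}, there is a subsequence of $I$ along which $\xi_{b_\nu+p}\to Az_p$ for all $p\in P$. Take $\nu$ large in this subsequence, and write $R=R_\nu$, $b=b_\nu$ and $b'=b+p$. The constants $C$ below do not depend on $A$ or $\nu$. From \eqref{OffS}, \eqref{OnS} and $X_{b'}\le K$,
\begin{equation}\label{Harmonics}
|f_{kb'}|\le C(A+K)R^{-s}\qquad\mbox{for all }k\ge1 .
\end{equation}

Consider the sum \eqref{Tau} for $\tau(b';f)$, and put $e=kb'-c$. The summand is unchanged when $c$ and $e$ are interchanged. So it is enough to examine the terms with $|c|\le|e|$. For these terms $|e|\ge kR/4$, and the modulus of the summand is at most
\[
|f_{kb'}|\,\frac{|c|\,|e|}{[c,b']^2}\,|f_c|\,|f_e| .
\]

Suppose first that $e\notin S$. We use \eqref{Harmonics} for $f_{kb'}$, \eqref{Crude} for $f_c$, and \eqref{OffS} for $f_e$. The summand is then bounded by
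\[
C(A+K)R^{-s}\,\frac{|c|^{1-m}(kR)^{1-s}}{[c,b']^2}\,g(e)^\alpha X_e\le C(A+K)R^{-2s-1}h_R(b',k,c)X_e .
\]
Since $Z_\nu\le K$, these terms add up to at most $C(A+K)KR^{-2s-1}$.

Suppose next that $e\in S$. As $|e|\ge R/4$, we have $e=\pm(b_\mu+p')$ with $\mu\ge\nu$ and $p'\in P$. The terms with $k=1$ and $e=b+p'$, $p'\ne p$, are the main terms. For them $c=p-p'$, and $[c,b']\ne0$ by the choice of $D$. In every other term, either $\mu>\nu$, or $\mu=\nu$ and $|c|\ge R/2$. Apply \eqref{Crude} to all three factors and use $|[c,b']|\ge1$. These other terms add up to at most
\[
C\sum_{k\ge1}(kR)^{-m}\Big(R^{2-2m}+\sum_{\mu>\nu}R_\mu^{1-m}\Big)\le CR^{2-3m}\le CR^{-2s-1},
\]
where we used $m>2\alpha+3$.

Each main term occurs twice in \eqref{Tau}. We conclude that
\begin{equation}\label{Leading}
\tau(b+p;f)=4\sum_{p'\ne p}\frac{(p-p')\cdot(b+p')}{[p-p',b+p]^2}\Real\big(\overline{f_{b+p}}\,f_{p-p'}\,f_{b+p'}\big)+O\big((A+K)KR^{-2s-1}\big).
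\end{equation}

\medskip\noindent
\textit{Passage to the limit.} Along our subsequence, $|b|^sq_{b+p}/A\to z_p$. By \eqref{OnS}, we can pass to a further subsequence along which
\[
b/R\to x_A\in D,\qquad|b|^s\tq_{b+p}/A\to\zeta_p^A,\qquad\big||\zeta_p^A|-1\big|\le CK/A .
\]
By Theorem \ref{Directional}(iii), the left side of \eqref{Leading} is the same for $q$ and $\tq$. Subtract the two formulas, multiply by $R|b|^{2s}/(4A^2)$, and let $\nu\to\infty$. This gives
\[
\Big|\sum_{p'\ne p}\frac{(p-p')\cdot x_A}{[p-p',x_A]^2}\Real\Big(\overline{\zeta^A_p}\,\tq_{p-p'}\,\zeta^A_{p'}-\overline{z_p}\,q_{p-p'}\,z_{p'}\Big)\Big|\le\frac{C(A+K)K}{A^2}.
\]
Finally, let $A\to\infty$ along a sequence for which $x_A\to x\in D$ and $\zeta_p^A\to\zeta_p$. We obtain \eqref{ProbeIdentity} with $W_{pp'}=(p-p')\cdot x/[p-p',x]^2$. By the choice of $D$, this number is finite and nonzero, and has the sign of $(p-p')\cdot\omega$.
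\end{proof}

\begin{proof}[Proof of Lemma \ref{Arithmetic}]
The set $B=\Lambda\cap RD$ has cardinality comparable to $R^2$. There are four classes modulo $2\Lambda$, and $|P|\le3$. So we can choose a class on which no $b+p$ belongs to $2\Lambda$. Let $B'$ be the part of $B$ in this class.

For an odd prime $\ell$ and $p\in P$, the number of $b\in B'$ with $b+p\in\ell\Lambda$ is $|B'|\ell^{-2}+O(1+R/\ell)$. Only primes $\ell\le CR$ can occur. Hence the number of $b\in B'$ for which some $b+p$ is not primitive is at most
\[
3\Big(\frac{\pi^2}8-1\Big)|B'|+O(R\log R)\le\frac34|B'|
\]
for large $R$. Thus a fixed positive proportion of $B$ meets the primitivity condition. It now suffices to bound the average over $b\in B$ of the sum in the lemma.

Fix $p$, $k$ and $c\ne0$, and put $b'=b+p$. In the averages below, we omit those $b$ with $[c,b']=0$. The integer $[c,b']$ has modulus at most $C|c|R$. It takes any given value on at most $CR$ points of $B$, since these points lie on a line. As $\alpha>1$,
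\[
\frac1{|B|}\sum_{b}\Big(\frac R{|[c,b']|}\Big)^{1/\alpha}\le\frac CR\sum_{1\le j\le C|c|R}\Big(\frac Rj\Big)^{1/\alpha}\le C|c| .
\]
Next, any two points $b$ for which $kb'-c\in j\Lambda$ are congruent modulo $(j/\gcd(j,k))\Lambda$. So $B$ contains at most $C(1+kR/j)^2$ such points. Since $g(kb'-c)\le Ck|c|R$,
\[
\frac1{|B|}\sum_bg(kb'-c)^{1/2}\le C\sum_{1\le j\le Ck|c|R}j^{1/2}\Big(\frac1{R^2}+\frac{k^2}{j^2}\Big)\le Ck^2|c|^2 .
\]
By the Cauchy--Schwarz inequality, the average of $h_R(b',k,c)^\gamma$ is at most $C(k|c|)^{3/2-(m-1)\gamma}$. By \eqref{Exponents}, $(m-1)\gamma>7/2$. This bound is therefore summable over $k\ge1$ and $c\in\Lambda\setminus0$.
\end{proof}

\subsection*{Determination of the moduli, the triple products and the phases}
\addcontentsline{toc}{subsection}{Determination of the moduli, the triple products and the phases}

Products $q_{\beta_1}q_{\beta_2}q_{\beta_3}$ with $\beta_1+\beta_2+\beta_3=0$ are classical translation invariants; see, for instance, \cite{AK}. Reflection conjugates them, so only their real parts can be recovered. We show that the real parts are determined and that they suffice.

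\begin{proof}[Proof of Theorem \ref{Main}]
Every set $P\subset\Gamma$ of two or three points that contains $0$ lies in a rational plane. There are countably many such sets. So, almost surely, Proposition \ref{Probe} holds for all of them, with one choice of $\Pi$ and $\omega$ for each.

Also almost surely, $q_\beta\ne0$ for all $\beta\ne0$, and the phases $\varphi(\beta)=\arg q_\beta\in\R/2\pi\Z$ satisfy
\begin{equation}\label{Independence}
\mbox{no nontrivial finite integer combination of the }\varphi(\beta),\ \beta\in\Gamma_+,\mbox{ vanishes.}
\end{equation}
Indeed, these phases are independent and uniformly distributed. Fix a sample with all these properties, and let $\tq$ be isospectral to $q$.

\medskip\noindent
\textit{(a) The moduli.} Let $c\in\Gamma\setminus0$ and $P=\{0,c\}$. Choose $z_0=1$ and $z_c=q_c/|q_c|$. Then \eqref{ProbeIdentity} at $p=c$ reads
\[
\Real\big(\overline{\zeta_c}\,\tq_c\,\zeta_0\big)=|q_c| .
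\]
Hence $|\tq_c|\ge|q_c|$ for every $c\ne0$. By Theorem \ref{Directional}(i), $\sum|\tq_c|^2=\sum|q_c|^2$. Therefore
\begin{equation}\label{Moduli}
|\tq_c|=|q_c|\qquad\mbox{for all }c\in\Gamma.
\end{equation}

\medskip\noindent
\textit{(b) The triple products.} Let $p_0,p_1,p_2\in\Gamma$ be distinct. We claim that
\begin{equation}\label{Triple}
\Real\big(\tq_{p_0-p_1}\tq_{p_1-p_2}\tq_{p_2-p_0}\big)=\Real\big(q_{p_0-p_1}q_{p_1-p_2}q_{p_2-p_0}\big).
\end{equation}
We may assume that $p_0=0$. Apply Proposition \ref{Probe} to $P=\{p_0,p_1,p_2\}$, indexing all quantities by $0,1,2$. For $i\ne j$, put
\[
u_{ij}=\overline{z_i}\,q_{p_i-p_j}z_j,\qquad\tilde u_{ij}=\overline{\zeta_i}\,\tq_{p_i-p_j}\zeta_j .
\]
Then $u_{ji}=\overline{u_{ij}}$, and likewise for $\tilde u$. By \eqref{Moduli}, $|\tilde u_{ij}|=|u_{ij}|$.

Take $z_1=1$. Choose $z_0$ and $z_2$ so that, for $j=0,2$, the number $u_{1j}$ is real and has the sign of $(p_1-p_j)\cdot\omega$. This is the sign of $W_{1j}$. Hence
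\[
W_{1j}\Real(\tilde u_{1j}-u_{1j})\le0,\qquad j=0,2 .
\]
By \eqref{ProbeIdentity} at $p_1$, these two numbers add up to zero. So both vanish. Since $u_{1j}$ is real and $|\tilde u_{1j}|=|u_{1j}|$, it follows that $\tilde u_{1j}=u_{1j}$ for $j=0,2$.

Now \eqref{ProbeIdentity} at $p_0$ gives $\Real\tilde u_{02}=\Real u_{02}$. Consequently,
\[
\Real(\tilde u_{01}\tilde u_{12}\tilde u_{20})=\Real(u_{01}u_{12}u_{20}).
\]
The factors $z_i$ and $\zeta_i$ cancel in these products, and \eqref{Triple} follows.

\medskip\noindent
\textit{(c) The phases.} For distinct $x_0,x_1,x_2\in\Gamma$, let
\[
\Phi(x_0,x_1,x_2)=\varphi(x_0-x_1)+\varphi(x_1-x_2)+\varphi(x_2-x_0),
\]
and define $\tilde\Phi$ in the same way from $\tq$. Since $\varphi$ is odd, $\Phi$ is an integer combination of the phases in \eqref{Independence}. The sum of its coefficients is odd, so the combination is nontrivial and $2\Phi\ne0$. By \eqref{Moduli} and \eqref{Triple}, there is then a unique sign $\epsilon(x_0,x_1,x_2)$ with $\tilde\Phi=\epsilon\Phi$. It does not depend on the order of the three points. We show that it is constant.

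For a fourth point $y$, both $\Phi$ and $\tilde\Phi$ satisfy
\begin{equation}\label{Cocycle}
\Phi(x_0,x_1,x_2)=\Phi(y,x_0,x_1)+\Phi(y,x_1,x_2)+\Phi(y,x_2,x_0).
\end{equation}
For all but finitely many $y\in\Gamma$, the three vectors $y-x_i$ are nonzero and are distinct, up to sign, from each other and from all $x_j-x_k$. For such $y$, insert $\tilde\Phi=\epsilon\Phi$ in the identity \eqref{Cocycle} for $\tilde\Phi$. By \eqref{Independence}, the coefficient of each $\varphi(y-x_i)$ in the resulting relation is zero. This says that the three signs on the right agree. Since $2\Phi(x_0,x_1,x_2)\ne0$, they also agree with the sign on the left.

Applying this three times, we obtain
\[
\epsilon(x_0,x_1,x_2)=\epsilon(y,x_0,x_1)=\epsilon(y',y,x_0)=\epsilon(y'',y',y),
\]
provided that $y$, $y'$ and $y''$ successively avoid finite sets. Given two triples, we can use the same $y,y',y''$ for both. So $\epsilon$ is constant.

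After replacing $\tq(x)$ by $\tq(-x)$ if necessary, we have $\epsilon=1$. Put $\chi(0)=1$ and $\chi(\beta)=\tq_\beta/q_\beta$ for $\beta\ne0$. Then $|\chi|=1$ and $\chi(-\beta)=\overline{\chi(\beta)}$. The identity $\tilde\Phi=\Phi$ gives $\chi(\beta+\beta')=\chi(\beta)\chi(\beta')$. Hence $\chi$ is a character of $\Gamma$, and $\chi(\beta)=e^{\ii\beta\cdot x_0}$ for some $x_0\in\R^n$. This means that $\tq(x)=q(x+x_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Baire}]
Let $m>n/2$ now be any integer. For $q\in H^m(\T;\R)$, set
\[
\rho(q)=\sup\big\{\operatorname{dist}_{L^2}(\tq,[q]):\tq\mbox{ is isospectral to }q\big\}.
\]
Since $[q]$ is compact in $L^2$, the potential $q$ is rigid if and only if $\rho(q)=0$.

We first show that $U_\eta=\{\rho<\eta\}$ is open in $H^m$ for every $\eta>0$. Suppose that $q^\nu\to q$ in $H^m$ and $\rho(q^\nu)\ge\eta$. Choose $\tq^{\,\nu}$ isospectral to $q^\nu$, at distance at least $\eta-1/\nu$ from $[q^\nu]$. By Theorem \ref{Directional}(i) and the equality of the means, the $\tq^{\,\nu}$ are bounded in $H^m$. A subsequence therefore converges uniformly to some $\tq$. By the min-max principle, each eigenvalue is Lipschitz continuous in the potential with respect to the uniform norm. So $\tq$ is isospectral to $q$. Its distance from $[q]$ is at least $\eta$, and hence $\rho(q)\ge\eta$.

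Next, choose $s\ge8n+17$ with $s>m+n/2$. The law of \eqref{Random} is then a Gaussian measure on $H^m(\T;\R)$. It has full support, because every Fourier mode has positive variance. By Theorem \ref{Main}, the rigid potentials are dense in $H^m$. They form the set $\bigcap_jU_{1/j}$, which is therefore a dense $G_\delta$.

Finally, $U_\eta\cap C^\infty$ is open in $C^\infty$. For every integer $m>n/2$, each $H^m$-ball meets $U_\eta$ in a nonempty open set, and this set contains a smooth function. Hence $U_\eta\cap C^\infty$ is dense in $C^\infty$. Baire's theorem completes the proof.
\end{proof}

\end{document}
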